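\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\bar\psi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Non-intersecting paths and phason fluctuations\\ of octagonal rhombus tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that uniformly random rhombus tilings with four edge directions have Gaussian phason fluctuations for an open set of slopes. The limit is a two-component logarithmically correlated field governed by a quadratic elastic energy.
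\end{abstract}

\section*{Introduction}

A tiling of the plane by rhombi with $n$ edge directions lifts to a surface in $\Z^n$. Its average direction is called the slope, and its $n-2$ transversal coordinates form the height function, or phason field. For $n=3$ these are lozenge tilings. This paper concerns the next case, $n=4$, where there are six tiles and the tilings are called octagonal.

Lozenge tilings are determinantal, and they are well understood. Gorin \cite{Gor} showed that their bulk limit in a hexagon is the extended sine process with kernel
\begin{equation}\label{sine}
K_{\phi,c}(x,y)=\frac1{2\pi i}\int_{e^{-i\phi}}^{e^{i\phi}}(1+cw)^{y}w^{x-1}dw .
\end{equation}
Here $(x,y)$ is the difference of two points, and the contour is the right arc of the unit circle for $y\le0$ and the left arc for $y>0$. Aggarwal \cite{Agg} extended this to general simply connected domains. The height fluctuations converge to the Gaussian free field in the plane \cite{KOS} and, by recent work of Huang \cite{Hua}, in simply connected polygons with connected liquid region.

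For $n\ge4$ there is neither a known determinantal formula nor a monotone coupling. This is the case relevant to quasicrystals. The random tiling hypothesis of Elser and Henley \cite{Els,Hen} predicts that entropy alone produces an elastic free energy quadratic in the gradient of the phason field, so that the field is Gaussian at large scales. The evidence is numerical (see \cite{LPW} for octagonal tilings), together with Bethe ansatz computations for other sets of tiles \cite{Wid,dGN}. We know of no earlier proof of a scaling limit, or even of unbounded variance, at any slope at which all six rhombi occur.

Our main result (Theorem 1) establishes the predicted fluctuations on an open set of slopes. For each of them we obtain a limit of uniform measures on periodic tilings, under which the phason field converges to the Gaussian field with spectral density
$$\cQ(k)^{-1}\frac{dk}{(2\pi)^2}.$$
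Here $\cQ(k)$ is a positive definite $2\times2$ matrix whose entries are quadratic forms in $k$. The local statistics are close to those of two independent processes (\ref{sine}). At the slopes we cover, two of the six tiles have small positive frequency. The slope with eightfold symmetry is not reached.

We write a tiling as two transversal families of non-intersecting paths, which interact weakly at these slopes, and apply the fermionic renormalization group. This method was brought to dimers by Giuliani, Mastropietro and Toninelli \cite{GMT17,GMT20}. Laslier and Lubetzky \cite{LL1,LL2} have recently obtained the Gaussian free field for tilted solid-on-solid and Ising interfaces. These works treat one height function. The idea of controlling the marginal couplings by Ward identities and the chiral anomaly is due to Benfatto and Mastropietro \cite{BM}. Mastropietro and Porta \cite{MP} treated several fermion species with fixed velocities. In our problem the parameter that makes the interaction small also makes the velocities degenerate, so these results cannot be quoted. We therefore give a complete construction, in the fixed point language of \cite{GMR}. It includes a short spectral proof that the beta function vanishes (Proposition \ref{fixed}).

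Section 1 defines the model and the paths, and Section 2 gives the fermionic representation. The theorem is stated and proved in Section 3 and discussed in Section 4. The correspondence between tilings and height functions is verified in the appendix.

\section{Tilings, heights and paths}
\subsection{The model}

Fix vectors $v_1,\dots,v_4\in\R^2$ with $\det(v_i,v_j)>0$ for $i<j$. A tile of type $ij$ is a parallelogram spanned by $v_i$ and $v_j$. Replacing $v_i$ by the $i$-th basis vector lifts an edge-to-edge tiling to a surface with vertices $n\in\Z^4$. We parametrize the surface by the projection
$${\rm pr}(n)=(n_1+n_2,\ n_3+n_4).$$
It sends tiles $12$ and $34$ to horizontal and vertical segments of length two, and the other four tiles to unit squares.

For $w\in\Z^4$ with $0<w_i<\ell$, let $\Omega(\ell,w)$ be the set of lifted tilings with periods
$$(\ell-w_1,\,w_1,\,w_4,\,-w_4),\qquad(-w_2,\,w_2,\,w_3,\,\ell-w_3),$$
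taken modulo translations by $\ker{\rm pr}$. We give this finite set the uniform measure.

For $u\in\Z^2$ let $H_1(u)$ be the coordinate $n_2$ of the edges lying over $[u,u+e_2]$, and let $H_2(u)$ be the coordinate $n_3$ of the edges lying over $[u,u+e_1]$. The \emph{phason field} is $H=(H_1,H_2)$. Its increments are
\begin{align*}
\sigma_1(u)&=H_1(u+e_1)-H_1(u),&\sigma_2(u)&=H_1(u)-H_1(u-e_2),\\
\sigma_3(u)&=H_2(u+e_2)-H_2(u),&\sigma_4(u)&=H_2(u)-H_2(u-e_1).
\end{align*}

\begin{proposition}\label{bij}
The field $H$ is well defined. It identifies $\Omega(\ell,w)$ with the set of functions $\Z^2\to\Z^2$, modulo constants, whose increments $\sigma_i$ are $\ell$-periodic with means $w_i/\ell$ and satisfy
$$\sigma_1,\sigma_3\in\{0,1\},\qquad\sigma_2,\sigma_4\ge0,\qquad\sigma_2\sigma_4=0 .$$
The numbers of tiles $12$ and $34$ centered over $u$ are $\sigma_2(u)$ and $\sigma_4(u)$.
\end{proposition}

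The \emph{slope} of a translation invariant measure is the vector $s=\mathbb E\sigma(0)\in\R^4$.

\subsection{Two families of paths}

Place a particle of \emph{flavor} 1 at each $u$ with $\sigma_1(u)=1$. From one row to the next these particles move weakly to the left and keep their order. A \emph{jump} of length $r\ge0$ starts at $(x,y)$, ends at $(x-r,y+1)$, and \emph{passes} the points $(x',y+1)$ with $x-r<x'\le x$. Then $\sigma_2(u)$ counts the jumps passing $u$. Flavor 2 is defined from $\sigma_3,\sigma_4$ in the same way, with the coordinates exchanged.

Call two jumps \emph{incompatible} if they have the same flavor and reverse the order of two particles, or if they have different flavors and pass a common point. By Proposition \ref{bij}, a tiling is a system of paths with no incompatible jumps.

\section{Fermionic representation}

Take Grassmann variables $\psi_{f,u},\bp_{f,u}$ for $f=1,2$ and $u\in(\Z/\ell\Z)^2$. Take also weights $m_f\le2$ and small $t_f>0$, and \emph{sources} $A_i(u)$, $1\le i\le4$. To a jump $j$ of flavor 1 and length $r$ from $u$ to $u'$ attach
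$$\xi_j=m_1t_1^r\,\bp_{1,u'}\psi_{1,u}\exp\Big(A_1(u)+\sum_{v\text{ passed by }j}A_2(v)\Big).$$
For flavor 2 use $m_2,t_2,A_3,A_4$. Given $\theta\in[0,2\pi)^4$, make the variables quasi-periodic, so that the momenta of the two flavors lie in the grids $(2\pi\Z^2+(\theta_2,-\theta_1))/\ell$ and $(2\pi\Z^2+(-\theta_3,\theta_4))/\ell$. Put
$$Z^\theta(A)=\int e^{-\sum\bp_{f,u}\psi_{f,u}}\sum_{\mathcal J\text{ compatible}}\ \prod_{j\in\mathcal J}\xi_j\ d\bp\,d\psi .$$

A set $\mathcal J$ contributes only if it is a system of closed paths. Its sign is $-1$ to the number of closed paths. For windings $w$ this number is $\gcd(w_1,w_2)+\gcd(w_3,w_4)$, because the particles keep their order. Hence
\begin{equation}\label{fourier}
Z^\theta(A)=\sum_w\pm e^{i\theta\cdot w}Z_w(A),\qquad Z_w(A)=Z_w(0)\,\mathbb E_w e^{\sum A_i(u)\sigma_i(u)} .
\end{equation}
Here $Z_w(0)\ge0$, and $\mathbb E_w$ is the uniform average over the systems with windings $w$. Indeed, all of them have the same weight $(m_1^{w_1}t_1^{w_2}m_2^{w_3}t_2^{w_4})^\ell$. We are therefore free to choose $m_f,t_f$.

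Let $P$ be the operator acting on the two flavors with the symbols
$$P_1(k)=1-m_1e^{-ik_2}(1+t_1e^{ik_1}),\qquad P_2(k)=1-m_2e^{-ik_1}(1+t_2e^{ik_2}).$$

\begin{proposition}\label{grass}
We have $Z^\theta(A)=\int e^{-\bp P\psi+\cV}d\bp\,d\psi$. The potential $\cV$ is the sum of $\xi_j-\xi_j|_{A=0}$ over jumps of length $0$ or $1$, and of products of $\xi_j$ with total length $r\ge2$. Such a product has at most $4r$ fields and diameter at most $Cr$. At $A=0$, the products of total length $r$ that meet a given site have total absolute coefficient at most $(C\max t_f)^r$.
\end{proposition}

\begin{proof}
Since $\xi_j^2=0$, the Mayer expansion gives exactly
$$\sum_{\mathcal J\text{ compatible}}\prod_{j\in\mathcal J}\xi_j=\exp\sum_{\mathcal J}\mathfrak u(\mathcal J)\prod_{j\in\mathcal J}\xi_j .$$
Here $\mathfrak u(\mathcal J)$ is the sum of $(-1)^{\#\text{edges}}$ over the connected spanning subgraphs of the incompatibility graph. Single jumps of length at most 1 give $P$ and the first group of terms. Any other connected $\mathcal J$ has $r\ge2$. It has at most $2r$ jumps, since each of its jumps of length 0 lies inside a longer one.

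To bound the coefficients, give a jump of length $r$ the activity $t_0^r$ and the size $\max(1,10r)$. It is incompatible with at most $r$ jumps of length 0, and with at most $r+r'+rr'$ jumps of length $r'\ge1$. So for a small absolute $t_0$, the sum of $(\text{activity})\,e^{\text{size}}$ over these jumps is at most the size of the given one. This is the Koteck\'y--Preiss condition \cite{KP}. It implies that $\sum|\mathfrak u(\mathcal J)|t_0^{r}\le C$, the sum being over connected sets meeting a given site.
\end{proof}

The same series defines $\cV$ in the plane. The potential on the torus differs from its periodization only by terms with $r\ge c\ell$.

\section{Passing to the limit: the renormalization group}
\subsection{Statement of the result}

Set
$$\phi_1=\pi s_1,\quad c_1=\frac{\sin\pi s_2}{\sin\pi(s_1-s_2)},\qquad \phi_2=\pi s_3,\quad c_2=\frac{\sin\pi s_4}{\sin\pi(s_3-s_4)}.$$
Let $\bar H(u)$ be $H(u)-H(0)$ minus its mean. For $F:\R^2\to\R^2$ put $H_N(F)=N^{-2}\sum_uF(u/N)\cdot\bar H(u)$.

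\begin{theorem}
For every $\delta>0$ there is $\eps_0>0$ with the following property. Suppose that $0<\eps<\eps_0$ and
$$\delta\le s_1,s_3\le1-\delta,\qquad\delta\eps\le s_2,s_4\le\eps .$$
Then there is a sequence $w(\ell)$ with $w(\ell)/\ell\to s$ such that the uniform measures on $\Omega(\ell,w(\ell))$ converge locally to a translation invariant measure $\mu_s$ of slope $s$. There is a real symmetric $2\times2$ matrix $\cQ(k)$ of quadratic forms, positive definite for $k\ne0$, such that the following holds under $\mu_s$.
\begin{enumerate}
\item[(i)] For every Schwartz function $F$ with $\int F=0$, the variable $H_N(F)$ converges in law to a centered Gaussian of variance $(2\pi)^{-2}\int\hat F^*\cQ^{-1}\hat F\,dk$.
\item[(ii)] As $|u|\to\infty$, the covariance matrix of $H(u)-H(0)$ is
$$\Big(\frac1{2\pi^2}\int_{|k|=1}\cQ(k)^{-1}|dk|+o(1)\Big)\log|u| .$$
\item[(iii)] For finite $U,U'\subset\Z^2$, the probability that $\sigma_1=1$ on $U$ and $\sigma_3=1$ on $U'$ is
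$$\det_{u,v\in U}K_{\phi_1,c_1}(u_1-v_1,u_2-v_2)\det_{u,v\in U'}K_{\phi_2,c_2}(u_2-v_2,u_1-v_1)+O(\eps^{1/9}),$$
with a constant depending only on $\delta$, $|U|$ and $|U'|$.
\end{enumerate}
\end{theorem}

We first define a renormalization map and find its fixed points (Sections 3.2--3.4). Then we choose the weights so that the lattice model flows to a fixed point, and construct $\mu_s$ (Sections 3.5 and 3.6). Finally we compute the cumulants of $H_N$ (Sections 3.7 and 3.8).

Throughout, $\eta=\eps^{1/8}$ and $a=\eta^2$. We fix, in this order, a small $\kappa>0$, a large integer $L$ and a large $h$, and then take $\eps$ small. Constants do not depend on $\eps$ unless we say so. The symbol $\tO$ allows a bounded number of extra factors $\eps^{-\kappa}$. We choose $\kappa$ so that $\tO(1)=O(\eta^{-1/4})$.

\subsection{Potentials and their norms}

Let $P^0$ be $P$ with $t_f=c_f$ and $m_f=|1+c_fe^{i\phi_f}|^{-1}$. The zeros of $P^0_f$ are $\pm p_f$, where $p_1=\pi(s_1,s_2)$ and $p_2=\pi(s_4,s_3)$. A \emph{species} is a pair $\beta=(f,\pm)$, and $p_\beta=\pm p_f$. The linear part of $P^0_f$ at $p_\beta$ is the symbol of an operator $D_\beta$, where
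$$D_{1,+}=\partial_2-q_1\partial_1,\quad D_{2,+}=\partial_1-q_2\partial_2,\quad D_{f,-}=\bar D_{f,+},\quad q_f=\frac{c_fe^{i\phi_f}}{1+c_fe^{i\phi_f}} .$$
The bar conjugates the coefficients. Both $|q_f|$ and ${\rm Im}\,q_f$ are of order $\eps$. Thus $D_\beta$ is uniformly elliptic in the \emph{own coordinates} of its flavor, which are $(x_1/\eps,x_2)$ for $f=1$ and $(x_1,x_2/\eps)$ for $f=2$. Integrals over $x\in\R^2$, and kernels of operators, are taken with respect to $dx/\eps$.

Let $\chi$ and $\rho$ be Fourier multipliers that act on species $\beta$ as smooth decreasing functions of $|D_\beta(k)|$. The first falls from 1 to 0 on $[1,2]$, and the second on $[3,4]$. On sources, $\rho$ acts as the same function of $|k|$. Put
$$\chi_L(k)=\chi(Lk),\qquad\mathsf C=\chi/D,\qquad\Gamma=(1-\chi)/D .$$

A \emph{potential} is a series in Grassmann fields $\psi_\beta(x),\bp_\beta(x)$, $x\in\R^2$, whose coefficients are complex measures. Every term has equally many $\psi$ and $\bp$ of each flavor. A potential may also be a formal power series in sources $A_i(x)$, which is then estimated degree by degree. Terms without Grassmann fields are called \emph{vacuum terms} and are always set aside. We write $V\equiv V'$ if two potentials agree on all fields with Fourier support in $\{|D_\beta|<3\}$.

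A potential is \emph{invariant} if it is preserved by all translations and by the phase rotation of each species. It is \emph{periodic} if, for some $a'\le a\eps$, it is preserved by the translations by $a'u$, $u\in\Z^2$, combined with the phases $e^{ip_\beta\cdot u}$. Invariant potentials are periodic.

For a coefficient $\mathsf v$ put
$$\|\mathsf v\|^\circ=\eps^{-1}\max_i\sup_\square\int_{x_i\in\square}(1+{\rm diam}\{x_1,x_2,\dots\})^3\,d|\mathsf v|,$$
where $\square$ runs over squares of side $\eps$. For periodic potentials this is comparable to the weighted mass per unit of area. Let $\|V\|^\circ=\|V\|^\circ_h$ be the sum of $h^n\|\mathsf v\|^\circ$ over all terms, $n$ being the number of Grassmann fields. The \emph{mass} $|V|$ is the same sum with total variations in place of $\|\mathsf v\|^\circ$.

For a vector of functions $\alpha=(\alpha_\beta)$, let $\delta_\alpha$ be the derivation $\psi\mapsto\alpha\psi$, $\bp\mapsto-\bp\alpha$. Our main norm is
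$$\|V\|=\|V\|^\circ+\sum_\alpha\|\delta_\alpha V\|^\circ .$$
The sum is over the four $\alpha$ that equal an own coordinate on both species of one flavor and vanish on the other flavor. For invariant potentials, $\|V\|^\#$ is defined in the same way with the eight $\alpha$ that equal an own coordinate on a single species.

Write $e^{\Delta_G}$ for convolution with the Grassmann Gaussian of covariance $G$, and put $I_GV=\log(e^{\Delta_G}e^V)$. Completing the square gives
\begin{equation}\label{square}
e^{\Delta_G}\big(e^{\bp Q\psi}\Psi\big)=\det(1-GQ)\,e^{\bp QM\psi}\,(e^{\Delta_{MG}}\Psi)(\bp M',M\psi),
\end{equation}
where $M=(1-GQ)^{-1}$ and $M'=(1-QG)^{-1}$.

\begin{lemma}\label{tree}
Let $G$ be translation invariant, let $\gamma^2$ be the total variation of its spectral measure, and let
$$\mathfrak d=\gamma^2+\eps\sum_{y\in\eps\Z^2}\sup_{|x-y|\le4\eps}(1+|x|)^3|G(x)| .$$
If $h\ge8(1+\gamma)$, the terms of the cumulant series $I_GV=\sum_k\mathcal E_G(V,\dots,V)/k!$ satisfy
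$$\|\mathcal E_G(V_1,\dots,V_k)\|^\circ_{h/2}\le k!\,\mathfrak d^{k-1}\prod\|V_i\|^\circ_h .$$
If some of the $V_i$ have finite mass, the mass of the cumulant obeys the same bound with their norms replaced by their masses.
\end{lemma}

\begin{proof}
We use the Brydges--Battle--Federbush formula \cite{GM,GMR}. It writes $\mathcal E_G$ as a sum over trees of contractions joining the $k$ vertices. Each tree line carries a factor $G$. The other contracted fields give an average of determinants $\det(\langle b_i,b_{i'}\rangle G(x-x'))$, with unit vectors $b_i$ attached to the vertices.

By Gram's inequality such a determinant costs at most $\gamma$ per field. If $n$ fields are contracted, there are at most $k!\,4^n$ trees. Each field therefore costs at most $h/2+4(1+\gamma)\le h$. Root the tree at the anchored vertex and integrate from the leaves. Each line costs $\mathfrak d$, since the weight is submultiplicative. For the last claim, root the tree at a vertex of finite mass, and use $|G|\le\gamma^2$ on the lines entering the other such vertices.
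\end{proof}

We have
\begin{equation}\label{comm}
e^{\Delta_G}\delta_\alpha e^{-\Delta_G}=\delta_\alpha+\Delta_{[\alpha,G]} .
\end{equation}
So $\delta_\alpha$ acts on a cumulant by acting on its arguments and by differentiating $G$ in the direction $-[\alpha,G]$. All the covariances that we integrate decay rapidly in own coordinates. Cauchy's estimate in $G$ then extends the lemma to $\|\cdot\|$ and $\|\cdot\|^\#$, with larger constants.

\subsection{One step}

For small $z=(z_\beta)\in\C^4$ put
$$M=\frac{1+z}{1+z\chi_L},\qquad G=\frac{\chi-M\chi_L}D,\qquad
\cR_zV=\Pi S\big[\bp zDM\psi+(I_GV)(\bp M,M\psi)\big].$$
Here $S$ is the substitution
$$\psi(x)\to\frac{\psi(x/L)}{(1+z)\sqrt L},\qquad\bp(x)\to\frac{\bp(x/L)}{\sqrt L},\qquad A(x)\to\frac{A(x/L)}L .$$
The map $\Pi$ applies $\rho$ to all fields and sources in the terms with $n\le4$. The symbol of $G$ is smooth, and its constant $\gamma$ is bounded uniformly in $L$. The map $\cR_z$ respects $\equiv$.

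On a torus, let $\langle\cdot\rangle$ denote the expectation with covariance $\mathsf C$. Write $\mathsf C=G+M\chi_L/D$ and apply (\ref{square}) to the covariance $\chi_L/((1+z)D)$. This gives
\begin{equation}\label{step}
\langle e^V\rangle=\det(1+z\chi_L)\ e^{\text{vacuum term}}\ \langle e^{\cR_zV}\rangle,
\end{equation}
where the torus on the right is $L$ times smaller.

The \emph{local terms} are
$$\Pi\int\Big(\sum_\beta\bp_\beta(\nu_\beta+y_\beta D_\beta+\zeta_\beta\bar D_\beta)\psi_\beta+\sum_{\beta<\beta'}\lambda_{\beta\beta'}\bp_\beta\psi_\beta\bp_{\beta'}\psi_{\beta'}\Big).$$
For periodic $V$, let $\Loc V$ be the local term with the same mass per unit area in these monomials, and the same first moments in the quadratic ones. The coefficients $\nu,y,\zeta,\lambda$ are functionals of $V$ that are bounded in $\|\cdot\|$ and respect $\equiv$. Let $\cL_0=\Pi Se^{\Delta_G}$ be the linear part of $\cR_0$. It multiplies the $\nu$-terms by $L$. It fixes the other local terms, because $G$ is odd.

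\begin{lemma}\label{contr}
The following maps of periodic potentials have norm at most $C(\eps L)^{-\kappa}$, where $C$ does not depend on $L$ or on large $h$:
\begin{enumerate}
\item[(a)] $(1-\Loc)\cL_0$ in $\|\cdot\|$, and also in $\|\cdot\|^\#$ for invariant potentials;
\item[(b)] $L^{-1}\cL_0$ followed by subtraction of the $\nu$-terms, in $\|\cdot\|^\circ$;
\item[(c)] $\cL_0$ on potentials linear in $A$, followed by subtraction of the terms $\Pi\int A_i\bp_\beta\psi_\beta$, in $\|\cdot\|^\circ$.
\end{enumerate}
In degree $r\ge2$ in the sources, $\|\cL_0\|^\circ\le(C/L)^{r-1}$.
\end{lemma}

\begin{proof}
The map $e^{\Delta_G}$ is bounded from radius $h$ to radius $h/2$ uniformly in $L$. For the $\delta_\alpha$-parts of the norm this follows from (\ref{comm}) and $\sup|[\alpha,G](x,x')|\le C$. The map $S$ multiplies the norm of a term with $n$ fields and $r$ sources by at most $L^{2-n/2-r}$. This settles all terms with $n/2+r>2$, and the quartic terms in (b).

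In the remaining terms, move all the smoothed fields to the position of one of them. Let $d$ be the diameter before scaling. The displacement in own coordinates is at most $d/(\eps L)$. The weighted error is therefore at most
$$C\min\big(1,d/(\eps L)\big)(1+d/L)^3\le C(\eps L)^{-\kappa}(1+d)^3 .$$
For the quadratic terms in (a), expand to first order. Let $d'\le d/\eps$ be the distance between the two fields in own coordinates. The error, including the scaling factor $L$, is at most
$$Cd'\min(1,d'/L)(1+d/L)^3\le Cd'(\eps L)^{-\kappa}(1+d)^3 .$$
The factor $d'$ is controlled by the $\delta_\alpha$-parts of the norm. Applying $\delta_\alpha$ to the error does not change the second bound. It multiplies the first by at most $C$ times one plus the factor that $\delta_\alpha$ puts on the original coefficient.

What is left is a pointwise product of smoothed fields, integrated against a quasi-periodic measure. The product has Fourier support in $|k|\le C/\eps$. The frequencies of the measure lie in $(p+2\pi\Z^2)/a'$, where $p$ is the signed sum of the $p_\beta$ and $a'\le a\eps$. The vectors $2p_1$, $2p_2$ and $2p_1\pm2p_2$ stay away from $2\pi\Z^2$. The monomials with $p=\pm4p_f$ vanish by anticommutation. So only $p=0$ and the zero frequency survive, and these give exactly the subtracted terms.
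\end{proof}

For each of the three maps $T$ in the lemma, $T^n$ is the same map with $L^n$ in place of $L$. Take $L^\kappa\ge4$ and define the \emph{adapted norm} $\|Y\|_*=\sup_{n\ge0}4^n\|T^nY\|$ from the corresponding norm. Then
$$\|Y\|\le\|Y\|_*\le C\eps^{-\kappa}\|Y\|,\qquad\|T\|_*\le1/4 .$$
Everything so far also holds with $h/2$ in place of $h$, and with the weight exponent 2 in place of 3.

Finally, put $\cR V=\cR_zV$ with $z=-y(\cL_0V)$. Use the coordinates $V=(\nu,g,Y)$, where $g=(\zeta,\lambda)\in\C^{10}$ and $Y$ is the rest of $V$, including its $y$-term. By Lemma \ref{tree}, $\cR$ is analytic on a ball of radius independent of $\eps$, and
\begin{equation}\label{map}
\cR(\nu,g,Y)=(L\nu+l_1Y,\ g+l_2Y,\ TY)+O(\|V\|^2).
\end{equation}
Here $T=(1-\Loc)\cL_0$, and $l_1,l_2$ are bounded linear maps.

\subsection{The Ward identity and the fixed points}

Given $\alpha$, let $Q=-[D,\alpha]$, which is multiplication by $-D\alpha$. Let
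$$E=[\alpha,\Gamma]+\Gamma Q\Gamma=\chi\alpha\Gamma-\Gamma\alpha\chi,$$
and let $\mathcal D$ be the derivation $\psi\mapsto\Gamma Q\psi$, $\bp\mapsto\bp Q\Gamma$. Define
$$\mathcal W(D,\Gamma)=\bp Q\psi+\delta_\alpha+\mathcal D+\Delta_E,\qquad U_\alpha(V)=e^{-V}\mathcal W(D,\Gamma)e^V .$$
Differentiating (\ref{square}) at $Q=0$ and using (\ref{comm}), we find
\begin{equation}\label{conj}
e^{\Delta_G}\,\mathcal W(D,\Gamma)\,e^{-\Delta_G}=\mathcal W(D,\Gamma+G)-{\rm tr}\,GQ .
\end{equation}

\begin{lemma}\label{ward}
In this lemma vacuum terms are included.
\begin{enumerate}
\item[(a)] On a torus, $\langle U_\alpha(V)e^V\rangle=0$ for every smooth periodic $\alpha$.
\item[(b)] Let $V$ be invariant and $\alpha$ linear. The derivative of $\cR_z$ at $V$ sends $U_\alpha(V)$ to a potential $\equiv LU_\alpha(\cR_zV)$, up to a vacuum term that does not depend on $V$.
\end{enumerate}
\end{lemma}

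\begin{proof}
(a) Use (\ref{conj}) with $G=\mathsf C$. The trace vanishes since $D\alpha$ has mean zero. The term $E$ of $\mathcal W(D,D^{-1})$ is zero, and its other terms vanish at $\psi=0$.

(b) Put $D'=(1+z)D$ and $\Gamma'=(1-\chi_L)/D'$. By (\ref{square}), the bracket in the definition of $\cR_z$ equals $I_{\Gamma'}(I_{-\Gamma}V+\bp zD\psi)$ up to a constant. The three operations in this expression conjugate $\mathcal W(D,\Gamma)$ successively into $\mathcal W(D,0)$, $\mathcal W(D',0)$ and $\mathcal W(D',\Gamma')$, up to constants. For the first and third this is (\ref{conj}). For the second it follows from $\delta_\alpha(\bp D\psi)=\bp[D,\alpha]\psi$. Then $S$ turns $(D',\Gamma',\alpha)$ into $(D,\Gamma,L\alpha)$.

The identity is analytic in $V$ and $z$, so it can be checked order by order. Modulo $\equiv$ we may apply $\rho$ to all fields of $V$ and cut off all symbols smoothly outside $\{|D|\le5\}$. Then each of the three operations is well defined at every order.
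\end{proof}

For linear $\alpha$ we need the diagonal value of $E$, which is the chiral anomaly. The commutator with $\alpha$ acts on symbols as the constant vector field $\mathsf d=-(D\alpha)\partial_D-(\bar D\alpha)\partial_{\bar D}$. So $E$ has the symbol $\chi\,\mathsf d\Gamma-\Gamma\,\mathsf d\chi$, whose integral is $-2\int\Gamma\,\mathsf d\chi$. Now $\chi$ is a function of $|D|^2=-D\bar D$. Integration in polar coordinates gives, on species $\beta$ of flavor $f$,
\begin{equation}\label{anomaly}
E_\beta(x,x)=\omega_\beta\,\bar D_\beta\alpha_\beta,\qquad\omega_\beta=\frac\eps{4\pi\,{\rm Im}\,q_f}\asymp1 .
\end{equation}

\begin{proposition}\label{fixed}
For every $g=O(\eta)$ the map $\cR$ has an invariant fixed point $W(g)=(\nu(g),g,Y(g))$. The functions $\nu(g)$ and $Y(g)$ are $\tO(|g|^2)$ and have Lipschitz constant $\tO(\eta)$ in $\|\cdot\|^\#$.

Let $\cL$ be the derivative of $\cR_z$ at $W(g)$, with $z$ held fixed, acting on invariant potentials with the norm $\|\cdot\|^\circ$. Its spectral subspace outside the disc of radius $L/2$ has dimension four, and $\cL=L$ on it.
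\end{proposition}

\begin{proof}
For given $g$, the first and third components of the equation $\cR W=W$ are solved by the contraction principle, using (\ref{map}). This gives $W=W(g)$ with the stated bounds. We have $\cR W=W+\mathfrak b$, where $\mathfrak b$ is a local term with only $\zeta$- and $\lambda$-coefficients. We must show that $\mathfrak b=0$.

By Lemma \ref{contr}(b), in the adapted norm $\cL/L$ is within $\tO(\eta)$ of a block triangular operator. Its diagonal blocks are the identity on the $\nu$-terms and a map of norm at most $1/4$. So the spectral subspace has dimension four, and $\nu$ maps it bijectively onto $\C^4$. Let $\varphi$ be the spectral projection followed by $\nu$. Then $\varphi\cL=\Lambda\varphi$ for a $4\times4$ matrix $\Lambda$. Also $\varphi=\lim\Lambda^{-n}\nu\cL^n$, so $\varphi$ respects $\equiv$. On the $\nu$-terms, $\varphi=\nu+\tO(\eta)$.

Let $\alpha$ be linear, with bounded gradient in own coordinates. Then $U_\alpha$ is a bounded quadratic polynomial map from $\|\cdot\|^\#$ to $\|\cdot\|^\circ_{h/2}$. Lemma \ref{ward}(b) gives
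\begin{equation}\label{key}
(\Lambda/L-1)\,\varphi\big(U_\alpha(W)\big)=\varphi\big(U_\alpha(W+\mathfrak b)-U_\alpha(W)\big).
\end{equation}
We use this twice, each time with $\alpha$ supported on one species $\beta$.

First take $D_\beta\alpha_\beta=1$ and $\bar D_\beta\alpha_\beta=0$. The four vectors $\varphi(U_\alpha(W))$ form the matrix $-1+\tO(\eta)$. Hence $\Lambda/L-1=\tO(|\mathfrak b|)$.

Next take $D_\beta\alpha_\beta=0$ and $\bar D_\beta\alpha_\beta=1$. Now $Q=0$, so $U_\alpha(W)=O(\eta)$, and the left side of (\ref{key}) is $\tO(\eta|\mathfrak b|)$. The right side is $\varphi((\delta_\alpha+\Delta_E)\mathfrak b)+\tO(\eta|\mathfrak b|)$. By (\ref{anomaly}),
$$(\delta_\alpha+\Delta_E)\mathfrak b\equiv\zeta_\beta(\mathfrak b)\int\bp_\beta\psi_\beta-\omega_\beta\sum_{\beta'\ne\beta}\lambda_{\beta\beta'}(\mathfrak b)\int\bp_{\beta'}\psi_{\beta'} .$$
As $\beta$ varies, every coefficient of $\mathfrak b$ appears here. Thus $|\mathfrak b|=\tO(\eta|\mathfrak b|)$. It follows that $\mathfrak b=0$, and then that $\Lambda=L$.
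\end{proof}

\subsection{Choice of the weights}

Parametrize the real weights near those of $P^0$ by $\tau_f=-P_f(p_f)/(a\eps)\in\C$, with $|\tau|\le2\eta$. This is possible because the differential of $-P_f(p_f)$ is $d\log m_f+q_f\,d\log t_f$. The weights change by $O(\eta a\eps)$.

We make the symbol exactly linear near the points $p_\beta$. With sums over the two species of each flavor, put
$$Q_0=\sum_\beta\chi\Big(\frac{k-p_\beta}{5a\eps}\Big)\big(D_\beta(k-p_\beta)-P(k)\big),\qquad\tilde P=P+Q_0,$$
$$\Gamma_0=\Big(1-\sum_\beta\chi\Big(\frac{k-p_\beta}{a\eps}\Big)\Big)\Big/\tilde P .$$
By Taylor's formula, near $p_f$ the function $Q_0/(a\eps)$ is the cutoff times $\tau_f+O(a)$. This holds together with derivatives in the variables $(k_1/a,k_2/(a\eps))$ for flavor 1, and symmetrically for flavor 2. Also $\tilde P/P^0=1+O(\eta)$.

Write $\tilde P^{-1}=\Gamma_0+(\tilde P^{-1}-\Gamma_0)$, and integrate $e^{\bp Q_0\psi+\cV}$ over the first summand by (\ref{square}). The second summand is the covariance of
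$$\psi_{f,u}=\sqrt a\sum_\beta e^{ip_\beta\cdot u}\psi_\beta(a\eps u),\qquad\bp_{f,u}=\sqrt a\sum_\beta e^{-ip_\beta\cdot u}\bp_\beta(a\eps u),$$
when the fields on the right have covariance $\mathsf C$. Make this substitution, replace $A(u)$ by $a\eps A(a\eps u)$, and apply $\Pi$. Call the result $V_0(\psi,A)$, and write $V_0$ for its value at $A=0$. The same operations on the torus give
\begin{equation}\label{first}
Z^\theta(A)=\det\tilde P\ \det(1-\Gamma_0Q_0)\ e^{\text{vacuum term}}\ \langle e^{V_0^{\rm tor}(\psi,A)}\rangle .
\end{equation}

Let us estimate $V_0$. The kernel of $M_0=(1-\Gamma_0Q_0)^{-1}$ is the identity up to weighted mass $O(\eta)$. The symbol $M_0\Gamma_0$ and its derivatives in the variables above are $O(1/|P^0|)$, and $\int dk/|P^0|=O(\log\eps^{-1})$. So, with the site $u$ placed at $a\eps u$, Lemma \ref{tree} applies with $\mathfrak d$ and the radius of order $\log\eps^{-1}$. A square of side $\eps$ contains $O(a^{-2})$ sites. By Proposition \ref{grass}, at $A=0$ the norm of $\cV$ is $O(\eps a^{-2}\log^C\eps^{-1})$. Therefore
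\begin{equation}\label{init}
V_0=\Pi\int\sum_f\big(\tau_f\,\bp_{f,+}\psi_{f,+}+\bar\tau_f\,\bp_{f,-}\psi_{f,-}\big)+O(\eta^2).
\end{equation}

The same estimates apply to the part of $V_0(\psi,A)$ linear in $A$, whose main contribution comes from single jumps. It equals $\Pi\int\sum_\beta(\cZ_0A)_\beta\bp_\beta\psi_\beta$, where
\begin{equation}\label{Z0}
\cZ_0A=(A_1+q_1A_2,\ A_1+\bar q_1A_2,\ A_3+q_2A_4,\ A_3+\bar q_2A_4).
\end{equation}
The error in $\|\cdot\|^\circ$ is $O(\eta)$ in the terms with $A_1,A_3$, and $O(\eps\eta)$ in the terms with $A_2,A_4$.

\begin{proposition}\label{tune}
One can choose $\tau$ so that $V_j=\cR^jV_0$ satisfies $\|V_j-W\|\le C\eta2^{-j}$ for all $j$, where $W=W(g)$ and $g=O(\eta)$.
\end{proposition}

\begin{proof}
Write $V_j=W(g_j)+(x_j,0,Y_j)$. Complex conjugation combined with the exchange of the signs of the species preserves $V_j$, so $x_j$ may be regarded as a point of $\C^2$. By (\ref{map}) and Proposition \ref{fixed}, as long as $\|V_j\|=O(\eta)$,
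\begin{align*}
|x_{j+1}-Lx_j|+|g_{j+1}-g_j|&\le C\|Y_j\|_*+\tO(\eta)|x_j|,\\
\|Y_{j+1}\|_*&\le\tfrac13\|Y_j\|_*+\tO(\eta)|x_j| .
\end{align*}
By (\ref{init}), $x_0-\tau$, $g_0$ and $\|Y_0\|_*$ are $\tO(\eta^2)$.

Let $O_j$ be the open set of $\tau$ such that $|x_i|<\eta2^{-i}$ for all $i\le j$. On its closure, induction gives $\|Y_i\|_*\le\eta^{3/2}2^{-i}$ and $|x_{i+1}-Lx_i|\le\eta2^{-i}$ for $i\le j$. It follows that $|x_j|=\eta2^{-j}$ on $\partial O_j$, and that $x_{j+1}$ is homotopic to $Lx_j$ there without vanishing. All zeros of $x_{j+1}$ in $O_j$ lie in $O_{j+1}$. So the degree of $x_j$ on $O_j$ at the origin does not depend on $j$, and for $j=0$ it equals one. The nested compact sets $\overline{O_j}$ are thus nonempty. Any common point works.
\end{proof}

From now on $\tau$, $W$ and the parameters $z_j$ of the steps are fixed. All perturbations of $V_j$ are transported by the same maps $\cR_{z_j}$.

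\subsection{The infinite volume measure}

Let $X_j=X$ be a potential of small mass. For $i\ge j$ put $X_{i+1}=\cR_{z_i}(V_i+X_i)-V_{i+1}$, and let $e_i$ be the change of the vacuum term in this step. The map $S$ multiplies the mass of a term by about $L^{-n/2}$, and $n\ge2$. So Lemma \ref{tree} gives $|X_{i+1}|\le|X_i|/2$ and $|e_i|\le C|X_i|$. Hence
$$\mathcal F_j(X)=\sum_{i\ge j}e_i$$
is analytic in $X$. A vacuum term of $X$ is simply added to this sum. By the same bounds, the sum is a Lipschitz function of the sequence $(V_i,z_i)$ in the supremum norm. In particular $\mathcal F_j\to\mathcal F_*$, the functional of the constant sequence $W$.

For a lattice source with $\sum|A_i(u)|\le\log^{-C}\eps^{-1}$, let $\mathcal F(A)$ be $\mathcal F_0(V_0(\cdot,A)-V_0)$ plus the change of the vacuum term in the initial step.

For each flavor, consider the twists for which both $\pm p_f$ are at distance at least $1/\ell$ from the momentum grid in one specified coordinate, namely $k_2$ for $f=1$ and $k_1$ for $f=2$. These $\theta$ contain a cube $\Theta_\ell$ of side one.

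\begin{proposition}\label{torus}
There are numbers $\Xi_\ell>0$ such that the following holds as $\ell\to\infty$, with constants depending on $\eps$.
\begin{enumerate}
\item[(a)] On $\Theta_\ell$ we have $|Z^\theta(0)|\ge c\,\Xi_\ell$, and $Z^\theta(0)/\det\tilde P$ has a continuous logarithm of bounded oscillation.
\item[(b)] $Z^\theta(A)-e^{\mathcal F(A)}Z^\theta(0)=o(\Xi_\ell)$, uniformly in all $\theta$ and in small $A$ with a fixed finite support.
\end{enumerate}
\end{proposition}

\begin{proof}
By continuity we may assume that no $p_\beta$ lies on the grid. At step $j$ the torus has side $\ell_j=a\eps\ell L^{-j}$. For $\theta\in\Theta_\ell$, all its modes satisfy $|D(k)|\ge c_0/\ell_j$, with $c_0$ independent of $\eps$. Start from (\ref{first}) and apply (\ref{step}) until the first index $j_*$ with $\ell_{j_*}<c_0/2$.

\emph{Comparison with the plane.} Let $\per V$ be the periodization of $V$, and use $\|\cdot\|^\circ$ without the weight on the torus. In the tree formula for $\cR_z(\per V)$, unfold the tree lines to the plane. The result differs from $\per\cR_zV$ only in that $G$ is periodized inside the determinants. For configurations of diameter less than $\ell_j/2$ this changes each entry by $O(\ell_j^{-3})$. The other configurations are suppressed by the weight. So one step produces an error $O(\eta\ell_j^{-3})$, also in the density of the vacuum term. The initial step is treated in the same way. The Lipschitz constant of $\cR_z$ is at most $L^2$, and therefore
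$$\|V_j^{\rm tor}-\per V_j\|^\circ\le C\eta\ell_j^{-3},\qquad j\le j_*,$$
uniformly in $\eps$. In particular all the series converge on the torus.

Now let constants depend on $\eps$. The vacuum term of step $j$ is independent of $\theta$ up to $O(1/\ell_j)$. By Poisson summation the same holds for $\log\det(1+z_j\chi_L)$, and for $\log\det(1-\Gamma_0Q_0)$ with $j=0$. Summing over $j$, we get
\begin{equation}\label{Zform}
Z^\theta(A)=\det\tilde P\ \exp\Big(c_\ell+O(1)+\sum_{i<j_*}e_i^{\rm tor}\Big)\ \big\langle e^{V_{j_*}^{\rm tor}+X_{j_*}^{\rm tor}}\big\rangle .
\end{equation}
Here $c_\ell$ does not depend on $\theta$, the term $O(1)$ is continuous in $\theta$ and independent of $A$, and the sum includes the initial step. As in the plane, $|X_i^{\rm tor}|+|e_i^{\rm tor}|\le C2^{-i}$. For fixed $i$, unfolding gives $e_i^{\rm tor}\to e_i$. So the sum tends to $\mathcal F(A)$ uniformly in $\theta$.

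\emph{The determinant.} Let $d_\beta$ be $\ell$ times the distance from $p_\beta$ to the grid. Since $\tilde P$ is linear near $p_\beta$, the function $\log|\tilde P|$ is a smooth function plus $\sum_\beta\sum_{i\ge i_0}b_\beta(2^i(k-p_\beta))$, with smooth compactly supported $b_\beta$. For $2^i\le\ell$, the grid sum of the $i$-th term differs from $\ell^2$ times its mean by $O(2^i/\ell)$. The remaining terms contribute $\log d_\beta+O(1)$. Thus $|\det\tilde P\,e^{c_\ell}|\asymp\Xi_\ell\prod d_\beta$ for a suitable $\Xi_\ell$.

\emph{The last factor.} On $\Theta_\ell$ no modes are left, so the last factor in (\ref{Zform}) equals one. This gives (a). For general $\theta$ a bounded number of modes remain. The factor is a polynomial of degree at most one in each $\mathsf C_\beta(k)$. Removing $X_{j_*}^{\rm tor}$ therefore changes it by $O(2^{-j_*}/\prod d_\beta)$. This gives (b).
\end{proof}

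By (\ref{fourier}), Parseval's identity and Proposition \ref{torus},
$$\sum_wZ_w(0)^2\,\big|\mathbb E_we^{\sum A\sigma}-e^{\mathcal F(A)}\big|^2=o\Big(\sum_wZ_w(0)^2\Big).$$
A diagonal argument gives a sequence $w(\ell)$ along which $\mathbb E_{w(\ell)}e^{\sum A\sigma}\to e^{\mathcal F(A)}$ for a countable dense set of small, real, finitely supported $A$. The uniform measures then converge, with all moments, to a translation invariant measure $\mu_s$. Its cumulants are the Taylor coefficients of $\mathcal F$, and by continuity this remains true for summable sources.

To find the slope, note that $\mathbb E_w\sigma_n(0)=w_n/\ell$. So on $\Theta_\ell$
$$(i\ell)^{-1}\partial_{\theta_n}\log Z^\theta(0)=\partial_{A_n(0)}\log Z^\theta(A)\big|_{A=0}\longrightarrow\mathbb E_{\mu_s}\sigma_n(0)$$
uniformly. On the other hand, $(i\ell)^{-1}\partial_{\theta_n}\log\det\tilde P$ is a Riemann sum for an average winding number of $\tilde P$ along coordinate circles. These winding numbers are those of $P^0$. The symbol $P_1^0$ winds $-1$ times in $k_2$ if $|k_1|<\pi s_1$, once in $k_1$ if $|k_2|<\pi s_2$, and otherwise not at all. The case of $P^0_2$ is symmetric. So the Riemann sum tends to $s_n$. Integrating across $\Theta_\ell$ and using (a), we get $\mathbb E_{\mu_s}\sigma_n(0)=s_n$. Hence also $w(\ell)/\ell\to s$.

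We can now prove (iii). Keep only the single-jump terms of $\cV$, and replace $M_0$ by 1 and all $V_j,z_j$ by 0. This changes $\mathcal F(A)$ by $O(\eta\log^C\eps^{-1})$, uniformly in the support of $A$. It turns $e^{\mathcal F(A)}$ into the expectation of the exponential of those terms with covariance $\tilde P^{-1}$. Replacing $\tilde P$ and $P$ by $P^0$ costs an error of the same order. For $A_2=A_4=0$ the result is
$$\det\big(1+(e^{A_1}-1)(1-1/P_1^0)\big)\,\det\big(1+(e^{A_3}-1)(1-1/P_2^0)\big).$$
Integration over $k_2$ shows that the kernel of $1-1/P_1^0$ is $m_1^yK_{\phi_1,c_1}(x,y)$, and the factor $m_1^y$ cancels in minors. Flavor 2 is symmetric. Cauchy's estimate in $A$ now gives (iii).

\subsection{Slowly varying sources}

In the rest of the proof the sources are formal variables, and we use the norm $\|\cdot\|^\circ$.

\begin{lemma}\label{source}
The fixed point $W$ extends to an invariant fixed point $W(\psi,b)$ of $\cR_z$ with four sources $b_\beta$. Its linear part is $\Pi\int\sum b_\beta\bp_\beta\psi_\beta+\tO(\eta)$.

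Take a periodic potential with sources $A$ whose value at $A=0$ is $V_0$ or $W$. Its iterates converge, in each degree, to $W(\psi,\cZ A)$ for a constant matrix $\cZ$. For the potential $V_0(\psi,A)$ of Section 3.5, the matrix $\cZ$ is invertible.
\end{lemma}

\begin{proof}
Consider the derivative of $\cR_z$ at $W$ on invariant potentials linear in one source. By Lemma \ref{contr}(c) it has a four-dimensional spectral subspace, $\tO(\eta)$-close to the local terms, with eigenvalues near 1. Setting the source equal to 1 is injective on this subspace, and intertwines the derivative with $\cL/L$. By Proposition \ref{fixed} the derivative is the identity on the subspace. Choose its basis $J_\beta$ dual to the functionals $\nu_\beta$, evaluated with the source equal to 1. This defines the linear part of $W(\psi,b)$.

Write the part of the $j$-th iterate linear in one source as $\sum\mathsf z_{j,\beta}J_\beta+Y_j$, with $\nu(Y_j)=0$. Lemma \ref{contr}(c) and Proposition \ref{tune} give
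$$\|Y_{j+1}\|_*\le\tfrac13\|Y_j\|_*+\tO(\eta2^{-j})|\mathsf z_j|,\qquad|\mathsf z_{j+1}-\mathsf z_j|\le C\|Y_j\|_*+O(\eta2^{-j})|\mathsf z_j| .$$
So $Y_j\to0$, and $\mathsf z_j$ converges to a vector which we take as a column of $\cZ$. For $V_0(\psi,A)$, each column differs from that of $\cZ_0$ by a relative error $\tO(\eta)$. By (\ref{Z0}), $\cZ_0$ has a bounded inverse once its columns are normalized. Hence $\cZ$ is invertible.

In degree $r\ge2$ a step is an affine map. Its linear part has norm at most $1/2$, and its constant part is a polynomial in the terms of lower degree. Existence and convergence follow by induction on $r$.
\end{proof}

For linear $\alpha$, define constant matrices $\cN$ and $\cB$ as follows. Put $\cN\nabla\alpha=\nu(U_\alpha(W))$. For constant $b$, let $b\cdot\cB\nabla\alpha$ be the part linear in $b$ of the vacuum density of $U_\alpha(W(\cdot,b))$. Denote the symbols of $\cN\nabla$ and $\cB\nabla$ by $\cN(k)$ and $\cB(k)$. These are $4\times4$ matrices of linear forms. By (\ref{anomaly}) and the equality $|\bar D_\beta(k)|=|D_\beta(k)|$,
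$$\cN(k)=\big(-1+O(\eta)\big)D(k),\qquad\cB(k)=-\omega\bar D(k)+\tO(\eta)D(k).$$
So $\cN(k)$ is invertible for $k\ne0$, and
\begin{equation}\label{T}
\cT(k):=-\cB(k)\cN(k)^{-1}=-{\rm diag}\big(\omega_\beta\bar D_\beta(k)/D_\beta(k)\big)+\tO(\eta).
\end{equation}

From here on, new constants may depend on $\eps$ and on the test functions. All the estimates are uniform under separate translations of the test functions. Let $\mathcal S_0$ be the class of functions with Fourier transform in $C_c^\infty(\R^2\setminus0)$. Write $A_R(x)=R^{-1}A(x/R)$.

Let $V_j(\psi,A)$ be the iterates in Lemma \ref{source}, and let $e_j(A)$ be the source-dependent vacuum term of step $j$. Put $\Phi_j(A)=\mathcal F_j(V_j(\cdot,A)-V_j)$, and define $\Phi_*(b)$ in the same way from $W(\psi,b)$. A superscript $(r)$ denotes the $r$-th derivative at zero. For Schwartz sources the potentials involved have finite mass, so
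\begin{equation}\label{limit}
\Phi_j^{(r)}(A^1,\dots,A^r)\longrightarrow\Phi_*^{(r)}(\cZ A^1,\dots,\cZ A^r)
\end{equation}
uniformly on bounded sets. If $\hat A$ has compact support and $R$ is large, then $\Pi$ does not change the source, and
\begin{equation}\label{rec}
\Phi_j(A_R)=e_j(A_R)+\Phi_{j+1}(A_{R/L}).
\end{equation}
The coefficients of $e_j$ are periodic and have bounded norms. Hence, uniformly in $j$,
\begin{equation}\label{vac}
e_j^{(r)}(A^1_R,\dots,A^r_R)=\mathbf 1_{r=2}\int A^1\cdot\mathsf c_jA^2+O(1/R),\qquad r\ge2,
\end{equation}
where the bounded matrix $\mathsf c_j$ is the density of $e_j^{(2)}$ at constant sources.

\begin{lemma}\label{gauss}
For $r\ge2$ and $b^1,\dots,b^r\in\mathcal S_0$,
$$\Phi_*^{(r)}(b_R^1,\dots,b_R^r)=\mathbf 1_{r=2}\int b^1\cdot\cT b^2+O(1/R).$$
\end{lemma}

\begin{proof}
Let $\alpha$ be a Schwartz function and let $X$ have small mass. Then $U_\alpha(W+X)$ has finite mass at radius $h/2$. Apply Lemma \ref{ward}(a) to the periodizations of $\alpha$ and $W+X$, with antiperiodic fields. The comparison in the proof of Proposition \ref{torus} applies to the constant sequence $W$, and no modes are left at the last step. Letting the torus grow, we obtain
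\begin{equation}\label{wardinf}
\frac d{dt}\,\mathcal F_*\big(X+tU_\alpha(W+X)\big)\Big|_{t=0}=0 .
\end{equation}

Take $W+X=W(\cdot,b)$. This potential is preserved by phase rotations, so each of the four parts of $U_\alpha$ vanishes for constant $\alpha$. We may thus replace the values of $\alpha$ by differences, and write these as integrals of $\nabla\alpha$ along segments. This gives $U_\alpha(W(\cdot,b))=U(\psi,b,\nabla\alpha)$, where $U(\psi,b,B)$ is an invariant potential linear in a new source $B$. Its norm is finite with radius $h/2$ and weight exponent 2.

Apply Lemma \ref{source} to $W(\psi,b)+U(\psi,b,B)$, keeping the terms of degree at most one in $B$. For constant sources, Lemma \ref{ward}(b) says that each step reproduces this potential modulo $\equiv$. So the iterates converge to $W(\psi,b+\cN B)$. The same lemma says that the vacuum term of $U$, added to the one produced by the step, gives the rescaled vacuum term of $U$, up to a term independent of $b$. The bilinear term $\int b\cdot\cB B$ is scale invariant. Hence the entries of $\mathsf c_j$ that pair $b$ with $B$ all vanish.

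Now write (\ref{wardinf}) with the sources $b$ and $\nabla\alpha$ dilated by $L^nR$. Apply (\ref{rec}) $n$ times and let $n\to\infty$. The errors in (\ref{vac}) form a geometric series. Using (\ref{limit}), we get
$$\Phi_*^{(r)}\big(b_R^1,\dots,b_R^{r-1},(\cN\nabla\alpha)_R\big)=-\mathbf 1_{r=2}\int b^1\cdot\cB\nabla\alpha+O(1/R).$$
It remains to choose $\hat\alpha=\cN(k)^{-1}\hat b^r$.
\end{proof}

\subsection{The limiting field}

Let $\xi_N(A)=N^{-1}\sum_{u,i}A_i(u/N)\sigma_i(u)$, and put $R_j=a\eps NL^{-j}$. Fix a large $R$, and choose $j$ with $R\le R_j<LR$. By (\ref{rec}), the cumulants of $\xi_N(A)$ are generated by $\Phi_j(A_{R_j})$ plus the vacuum terms of the earlier steps. These include the initial step, which also satisfies (\ref{vac}).

Combine (\ref{limit}), (\ref{vac}) and Lemma \ref{gauss}. For $A^1,\dots,A^r\in\mathcal S_0$ and $r\ge2$, the joint cumulant of the $\xi_N(A^i)$ equals
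\begin{equation}\label{cum}
\mathbf 1_{r=2}\int A^1\cdot\big(\mathsf c^{(j)}+\cZ^t\cT\cZ\big)A^2+O(1/R)+o(1),\qquad N\to\infty,
\end{equation}
where $\mathsf c^{(j)}=\sum_{i<j}\mathsf c_i$. Since $R$ is arbitrary, all cumulants of order at least three tend to zero.

Next we use that $\sigma$ is a gradient. Put
$$\dv A=(\partial_1A_1+\partial_2A_2,\ \partial_2A_3+\partial_1A_4),$$
and let $d(k)$ be the symbol of this operator. For $A\in\mathcal S_0$ there are $A^N\to A$, with the same Fourier support, whose lattice divergence with mesh $1/N$ equals $\dv A$. Summation by parts gives
$$\xi_N(A^N)-\mathbb E\xi_N(A^N)=-H_N(\dv A).$$
So the expression (\ref{cum}) vanishes whenever $\dv A^1=0$. Finitely many integrals $\int A^1\cdot\mathsf cA^2$ with $\dv A^1=0$ determine a constant matrix $\mathsf c$, because the kernels of the $d(k)$ span $\C^4$. Hence $\mathsf c^{(j)}$ converges to some $\mathsf c$.

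The limiting covariance is symmetric and vanishes on $\ker d(k)$, so
$$\mathsf c+\cZ^t\cT(k)\cZ=d(k)^*\Sigma(k)d(k).$$
The matrix $\Sigma(k)$ is nonnegative. It is even in $k$, and hence real symmetric. For $F\in\mathcal S_0$ we have shown that $H_N(F)$ tends to a Gaussian of variance $(2\pi)^{-2}\eps^{-1}\int\hat F^*\Sigma\hat F\,dk$.

We claim that $\Sigma^{-1}$ exists and is quadratic. The matrix
$$d^*\Sigma\,d\,\cZ^{-1}\cN=\mathsf c\,\cZ^{-1}\cN-\cZ^t\cB$$
is linear in $k$. So each entry of the $2\times4$ matrix $\mathsf N=\Sigma\,d\,\cZ^{-1}\cN$ becomes linear when multiplied by $k_1$, and also when multiplied by $k_2$. Therefore $\mathsf N$ is constant.

Suppose that $\mathsf N$ has rank less than two. Since $d\,\cZ^{-1}\cN$ is onto, there is $y\ne0$ with $\Sigma(k)y=0$ for all $k$. For $x=(y_1,0,0,y_2)$ we have $d(k)x=ik_1y$. So $\cT(k)\cZ x$ does not depend on $k$. This contradicts (\ref{T}): take $\beta$ with the largest $|(\cZ x)_\beta|$, and note that $\bar D_\beta/D_\beta$ runs over the whole unit circle.

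Thus $\mathsf N$ has a constant right inverse $\mathsf N'$, and $\Sigma^{-1}=d\,\cZ^{-1}\cN\mathsf N'$ has quadratic entries. We put $\cQ=\eps\Sigma^{-1}$. This proves (i) for $F\in\mathcal S_0$.

It remains to treat low and high frequencies. For any $A$ with $\hat A\in C_c^\infty$, formulas (\ref{rec}) and (\ref{vac}) give ${\rm Var}\,\xi_N(A)=O(\log N)$. So the spectral measure of $\sigma$ has no atom at the origin. The increments of $H$ are therefore described by a matrix spectral measure $\varrho$ on $[-\pi,\pi)^2\setminus0$.

Choose a real even $\Psi\in\mathcal S_0$ with $\sum_{n\in\Z}\hat\Psi(2^nk)^2=1$. By what we have proved, the masses of the measures $\hat\Psi(2^nk)^2\varrho(dk)$ are bounded. For a Schwartz function $F$ with zero integral this gives
$$\limsup_{N\to\infty}{\rm Var}\,H_N(F)\le C\sum_{n\in\Z}\ \sup_{2^n\le|k|\le2^{n+1}}|\hat F(k)|^2 .$$
Such an $F$ can be approximated by elements of $\mathcal S_0$ in the norm on the right. This completes (i).

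Finally, the covariance matrix of $H(u)-H(0)$ is
$$\sum_n\int2(1-\cos k\cdot u)\,\hat\Psi(2^nk)^2\varrho(dk).$$
Our estimates are uniform under translations of the test functions. So replacing $\varrho$ by $(2\pi)^{-2}\cQ^{-1}dk$ changes the $n$-th term by $o(1)$ as $n\to\infty$, uniformly in $u$. The terms with $2^n>|u|$ sum to $O(1)$. Summing the others gives (ii), and Theorem 1 is proved.

\section{Analysis of the result}
\subsection{Phason elasticity}

Write $\cQ_{ff'}(k)=\sum_{i,j}\mathcal K^{ij}_{ff'}k_ik_j$. The limit in Theorem 1 is the Gaussian field with formal density
$$\exp\Big(-\frac12\int\sum\mathcal K^{ij}_{ff'}\,\partial_iH_f\,\partial_jH_{f'}\,dx\Big).$$
This is the local square-gradient energy postulated in \cite{Hen}. Its origin is purely entropic, since all tilings with given periods are equally likely. With one height function, a linear change of coordinates turns such an energy into the Dirichlet integral. With two this is generally impossible, which is why the proof uses no rotational symmetry.

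\subsection{The range of slopes}

The theorem covers an open cone of slopes around the segment $s=(\frac12,t,\frac12,t)$, for small $t>0$. Eightfold symmetry corresponds to $t=(\sqrt2-1)/2$ on the same line, and our expansion does not reach it. We also do not prove convergence for every sequence of periods with $w/\ell\to s$, or identify $\mathcal K$ with the Hessian of the entropy. By analogy with \cite{Gor,Agg}, we expect the measures $\mu_s$ to be the bulk limits in a large octagon at the points where the local slope is $s$.

\section{Appendix. Tilings and pairs of height functions}

We prove Proposition \ref{bij}. A different encoding by two path families on a square grid is used in \cite{DMB}.

The projection of a periodic lifted tiling to the plane has degree one, and all its tiles are positively oriented. Both facts persist when the $v_i$ are deformed with $\det(v_i,v_j)>0$, so the projection remains a tiling. Let $v_1,v_2\to e_1$ and $v_3,v_4\to e_2$. In the limit, the tiles other than $12$ and $34$ cover each unit square once.

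Near the limit, a short transversal through the midpoint of a horizontal grid segment meets only edges of types $1,2$, separated by tiles $12$. So all the edges over this segment have the same $n_3$, and $H_2$ is well defined. The same holds for $H_1$. The increments $\sigma_1,\sigma_3\in\{0,1\}$ record the type of the tile over a square.

Project the surface to the coordinates $(n_1,n_2,n_3+n_4)$. The squares of row $y$ become a wall over the lattice path $x\mapsto(x-H_1(x,y),H_1(x,y))$. The surface has no boundary, so the tiles $12$ at level $y$ fill the region between the paths of rows $y-1$ and $y$. Hence $\sigma_2\ge0$ counts these tiles, and $H$ determines their positions. The same argument applies to $\sigma_4$. A tile $12$ and a tile $34$ centered over the same point would cross, so $\sigma_2\sigma_4=0$.

Conversely, let $H$ satisfy the conditions, and place tiles by these rules. A tile $12$ centered over $u$ needs the same value of $n_3$ on both sides of $u$. This holds because $\sigma_4(u)=0$, and the case of tiles $34$ is symmetric. The boundaries of the tiles cancel. We obtain a periodic cycle of positively oriented tiles, which has degree one by the same deformation. It covers almost every point of the plane exactly once, and is therefore a tiling.

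\end{document}
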